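\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,fullpage,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Local limit theorems for loop-erased random walk\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A uniform local limit theorem is proved for the position of loop-erased random walk on $\Z^3$ after exactly $n$ steps. The limiting density is continuous and vanishes at the origin. Local limit theorems with smooth limiting densities are also obtained for the length of loop-erased random walk in a ball, and for the distance between two points in the uniform spanning tree of $\Z^3$.
\end{abstract}

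\section{Introduction}

The central limit theorem for simple random walk has a local form (see \cite{LL}, Chapter 2), which gives the probability of being at one site at one time. For self-avoiding paths, a statement of the same kind, with an anomalous exponent and a non-Gaussian profile, belongs to the scaling picture of polymer physics (see \cite{MS}). For Lawler's loop-erased random walk \cite{L80} on $\Z^3$, much of this picture is now rigorous. Kozma \cite{Koz} constructed the scaling limit, and Shiraishi \cite{Shi} established the growth exponent. Li and Shiraishi \cite{LS1,LS2}, and then Hern\'andez-Torres, Li and Shiraishi \cite{HLS}, proved convergence in the natural parametrisation and found the asymptotics of the probability that a given site is ever visited. These results average over either the site or the time. In this article we obtain the asymptotics when both are fixed.

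We first fix notation. Write $\|\cdot\|$ for the supremum norm, in which distances are measured unless otherwise stated. Let $Q(x,r):=\{y\in\Z^3:\|y-x\|\le r\}$ and $\partial Q(x,r):=\{y\in\Z^3:\|y-x\|=\lfloor r\rfloor\}$, omitting $x$ when $x=0$. We write $n\equiv x$ if $n$ and $x_1+x_2+x_3$ have the same parity. A nearest-neighbour path $\omega$ has length $|\omega|$, weight $p(\omega):=6^{-|\omega|}$ and chronological loop-erasure $\LE(\omega)$, and $\oplus$ denotes concatenation. Let $S$ be simple random walk on $\Z^3$ started from $0$, and let
\[\gamma:=\LE(S[0,\infty))\]
be the infinite loop-erased random walk. Its growth exponent is $\beta\in(1,5/3]$. By \cite{HLS}, $n^{-1/\beta}\gamma(n)$ converges in distribution. Our main result is the following.

\begin{thm}\label{main}
The limit law of $n^{-1/\beta}\gamma(n)$ has a bounded continuous density $f$ on $\R^3$, with $f(0)=0$, and
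\[\lim_{n\to\infty}\ \sup_{x\in\Z^3:\,x\equiv n}\left|n^{3/\beta}\,\bP(\gamma(n)=x)-2f(n^{-1/\beta}x)\right|=0.\]
\end{thm}

In particular, $\max_x\bP(\gamma(n)=x)\sim 2\|f\|_\infty n^{-3/\beta}$. At a typical site, the bound $\bP(\gamma(n)=x)\le\bP(x\in\gamma)\le C\|x\|^{\beta-3}$ supplied by the one-point function is too large by a factor of $n$. To our knowledge, even the existence of a density was not previously known.

The same estimates apply to two other basic quantities. Let $M_R$ be the length of the loop-erasure of $S$ stopped on leaving the Euclidean ball of radius $R$. This has no fixed parity, so we average over two consecutive values.

\begin{thm}\label{length}
The limit law of $R^{-\beta}M_R$ has a $C^\infty$ density $g$, and
\[\lim_{R\to\infty}\sup_{n\in\Z}\left|R^\beta\,\frac{\bP(M_R=n)+\bP(M_R=n+1)}{2}-g(R^{-\beta}n)\right|=0.\]
\end{thm}

Let $d_{\mathcal U}$ be the graph distance in the uniform spanning tree of $\Z^3$.

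\begin{thm}\label{ust}
There is a constant $C$ such that $\bP(d_{\mathcal U}(0,x)=n)\le C\|x\|^{-\beta}$ for all $n$ and $x\ne0$. If $\|x^k\|\to\infty$ and $\|x^k\|^{-\beta}d_{\mathcal U}(0,x^k)$ converges in distribution, then the limit has a $C^\infty$ density $\tilde g$, and
\[\lim_{k\to\infty}\sup_{n\equiv x^k}\left|\|x^k\|^\beta\,\bP(d_{\mathcal U}(0,x^k)=n)-2\tilde g(\|x^k\|^{-\beta}n)\right|=0.\]
\end{thm}

For convergence in distribution of these distances under dyadic scaling, see \cite{ACHS}, Section 7. Our proofs give neither a rate of convergence nor a formula for the densities.

We obtain Theorem \ref{main} from weak convergence and equicontinuity, as was done for random walks on graphs in \cite{BH,CH}. There, equicontinuity comes from the heat equation. Since $\gamma$ is not Markov, we obtain it instead by resampling many small pieces of $S$, chosen so that they contribute to the length of $\gamma$ in an exactly independent way. Extracting independent summands by conditioning is a classical route to local limit theorems \cite{DT,PP}, and local patterns were used to delocalise the endpoint of self-avoiding walk in \cite{DGHM}. The additional difficulties here are that pieces of every size are needed, and that the estimates must survive conditioning on the rare event $\{x\in\gamma\}$.

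Section \ref{proof} lists the results we quote and reduces Theorem \ref{main} to three regularity estimates. The pieces to be resampled are built in Section \ref{cut}, and the conditioning is treated in Section \ref{esc}. The three estimates are proved in Sections \ref{time}, \ref{space} and \ref{origin}. Theorems \ref{length} and \ref{ust} are proved in Section \ref{len}.

\section{Proof of the main theorem}\label{proof}

Let $\tau_r$ be the first time that $\gamma$ visits $\partial Q(r)$, and let $T_x\in[0,\infty]$ be the time at which it visits $x$. We call $j$ a \emph{cut time} of a path $\omega$ if $\omega[0,j]$ is disjoint from $\omega[j+1,|\omega|]$. In that case $\LE(\omega)=\LE(\omega[0,j])\oplus\LE(\omega[j,|\omega|])$. Constants $c,C\in(0,\infty)$ may change from line to line, and $\bP_y$ is the law of simple random walk from $y$.

We use freely the standard estimates for simple random walk in \cite{LL}: Donsker's theorem, the Harnack inequality, the bound $C/d$ for the Green function at distance $d$, and the bound $Cs/d$ for the probability of hitting a cube of radius $s\ge1$ from distance $d$. We also use Wilson's algorithm rooted at infinity, which on $\Z^3$ generates a one-ended tree \cite{BLPS,Pem}. The remaining inputs are as follows.

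\begin{enumerate}
\renewcommand{\labelenumi}{(F\arabic{enumi})}
\item (\cite{HLS}, Theorems 1.7 and 1.8.) As $r\to\infty$, the linearly interpolated curve $(r^{-1}\gamma(r^\beta t))_{t\ge0}$ converges in distribution, locally uniformly, to a continuous curve. Also $R^{-\beta}M_R$ converges in distribution as $R\to\infty$.

\item (\cite{Shi}, Theorem 1.4, and \cite{LS1}, Corollary 1.3, transferred to $\gamma$ by \cite{Mas}, Corollary 4.5.) For $r,\lambda\ge1$, we have $\bP(\tau_r\ge\lambda r^\beta)\le Ce^{-c\sqrt\lambda}$.

\item (\cite{Shi}, Section 6, and \cite{LS1}, Corollary 1.3.) The probability that an independent walk from $0$, observed from time $1$ until it hits $\partial Q(r)$, avoids $\gamma[0,\tau_r]$ is at most $Cr^{\beta-2}$.

\item (\cite{Lcut}.) There is $\zeta\in(0,1)$ such that $\bP(S[0,n]\cap S[n+1,2n]=\emptyset)\le Cn^{-\zeta}$, and such that, with probability at least $c$, the path $S[0,n]$ has at least $cn^{1-\zeta}$ cut times.

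\item (\cite{Lbook}, Lemma 7.2.1.) The paths of given length and starting point admit a bijection that preserves the multiset of directed edges, and takes the forward loop-erasure to the loop-erasure performed backwards in time.

\item (\cite{SS}, Theorems 3.1 and 6.1.) Given $L,a,\varepsilon>0$, there is $\delta>0$ such that, for large $r$, the following hold with probability at least $1-\varepsilon$. (i) Every subpath of $\gamma$ whose endpoints lie in $Q(Lr)$ and are within $\delta r$ of each other has diameter at most $ar$. (ii) From every $v\in Q(Lr)$ within $\delta r$ of $\gamma$, an independent walk hits $\gamma$ before leaving $Q(v,ar)$ with probability at least $1-\varepsilon$.
\end{enumerate}

In \cite{SS}, (F6) is stated for the loop-erased walk in a ball. It transfers to $\gamma$ because, for a ball of radius $Ar$ with $A$ large, the two paths agree up to their last visits to $Q((L+a)r)$ with probability close to one.

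The three estimates that we need are these.

\begin{propn}\label{ptime}
For $x\neq0$ and integers $n,n'\equiv x$,
\[\bP(T_x=n)\le C\|x\|^{-3},\qquad|\bP(T_x=n)-\bP(T_x=n')|\le C\|x\|^{-3-\beta}|n-n'|.\]
\end{propn}

\begin{propn}\label{pspace}
For every $\varepsilon>0$ there is $\delta>0$ such that, if $\|x\|$ is large, $\|x-x'\|\le\delta\|x\|$, $n\equiv x$ and $n\equiv x'$, then $|\bP(T_x=n)-\bP(T_{x'}=n)|\le\varepsilon\|x\|^{-3}$.
\end{propn}

\begin{propn}\label{porigin}
We have
\[\lim_{\varepsilon\to0}\limsup_{n\to\infty}\sup_{\|x\|\le\varepsilon n^{1/\beta}}n^{3/\beta}\,\bP(T_x=n)=0.\]
\end{propn}

\begin{proof}[Proof of Theorem \ref{main}]
For $x\equiv n$, set $f_n(n^{-1/\beta}x):=\frac12n^{3/\beta}\bP(T_x=n)$. By Proposition \ref{ptime}, $f_n(y)\le C\|y\|^{-3}$. Together with Propositions \ref{pspace} and \ref{porigin}, this shows that the $f_n$ are uniformly bounded, asymptotically equicontinuous and uniformly small at infinity. By the Arzel\`a--Ascoli argument, every subsequence has a further subsequence along which $\sup|f_n-f|\to0$, where $f$ is bounded and continuous with $f(0)=0$.

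The domain of $f_n$ has one point per volume $2n^{-3/\beta}$. Hence, along this subsequence, $\bE\,\phi(n^{-1/\beta}\gamma(n))\to\int\phi f$ for every continuous $\phi$ of compact support. By (F1), $f$ is the density of the limit law, and so it does not depend on the subsequence.
\end{proof}

\section{Cut times and switches}\label{cut}

In this section we construct pieces of path that can be exchanged for one another so as to alter the loop-erased length by a prescribed order of magnitude. Chains of tubes containing cut points have been used to control loop-erasures before, see \cite{ACHS,SW}.

\begin{lem}\label{bead}
Let $\delta\in(0,1)$. For all large $s$, the walk $S$ run for a suitable deterministic time has the following properties with probability at least $c(\delta)>0$. It stays within $\delta s$ of the segment $[0,se_1]$, it ends within $\delta s$ of $se_1$, and it has a cut time up to which it lies in $\{y_1\le s/2+\delta s\}$ and from which it lies in $\{y_1\ge s/2-\delta s\}$.
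\end{lem}

\begin{proof}
By (F4), for large $n$ the expected number of cut times of $S[0,n]$ within $an$ of either end is at most $C(an)^{1-\zeta}$. So for small $a$ there is a cut time in $[an,(1-a)n]$ with probability at least $c$.

Brownian motion in $\R^3$ does not hit a given line at a positive time. By Donsker's theorem and time reversal, there is therefore $\varepsilon\in(0,1)$ such that, with probability at least $c/2$, we have in addition that $S[0,n]\subset Q(\sqrt n/\varepsilon)$, that $S[an,n]$ is further than $2\varepsilon\sqrt n$ from $\R e_1$, and that $S[0,(1-a)n]$ is further than $2\varepsilon\sqrt n$ from $S_n+\R e_1$.

Take $n=\lfloor(\varepsilon\delta s/4)^2\rfloor$. Precede and follow such a path by pieces of $\lfloor s^2\rfloor$ steps, each of which, relative to its starting point, stays within $\varepsilon\sqrt n/2$ of $[0,se_1/2]$ and ends within $\varepsilon\sqrt n/2$ of $se_1/2$. These requirements have probability at least $c(\delta)$. The two added pieces lie within $\varepsilon\sqrt n$ of the two lines above. They are therefore disjoint, the first avoids the middle piece after its cut time, and the last avoids the middle piece up to its cut time. So the cut time persists, and the other properties are immediate.
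\end{proof}

For an integer $s$, a \emph{crossing} is a path $\omega$ that starts in $U:=Q(s/100)$, ends at its first visit to $U':=Q(se_1,s/100)$, and satisfies:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\omega$ stays within $s/10$ of $[0,se_1]$;
\item $\omega$ has cut times $j<k$ with $\omega[j,|\omega|]\subset\{y_1>s/5\}$ and $\omega[0,k]\subset\{y_1<4s/5\}$;
\item $|\LE(\omega[j,k])|\ge\kappa s^\beta$.
\end{enumerate}
Here $\kappa$ is the constant of the next lemma. We fix one choice of $(j,k)$ for each crossing.

\begin{lem}\label{crossing}
There are $\kappa,c_0>0$ such that, for all large $s$, there is a probability measure $H$ on $U'$ with the following property. For $y\in U$ and $y'\in U'$, the crossings from $y$ to $y'$ have total weight at least $c_0H(y')$.
\end{lem}

\begin{proof}
Starting from $y$, concatenate two paths as in Lemma \ref{bead}, with $29s/60$ in place of $s$ and $\delta=1/400$. With probability at least $c$ this gives a path that satisfies (i) and (ii), avoids $U'$, and ends in $W:=Q(\frac{29}{30}se_1,s/80)$. Its two cut points are at least $s/3$ apart.

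From $W$, the walk avoids $Q(2s)\cap\{y_1\le4s/5\}$ for ever with probability at least $c$. In that case $\LE(\omega[0,k])$ is an initial segment of the infinite loop-erasure. Hence the paths above that violate (iii) have total weight at most
\[C\,\bP\big(\gamma[0,\tau_{2s}]\text{ has a subpath of diameter}\ge s/3\text{ and length}<\kappa s^\beta\big).\]
By (F1) and (F2), this is as small as we like for small $\kappa$ and large $s$. We may thus impose (iii) as well.

Finally, continue the path from $W$ until it hits $U'$, requiring it to stay in $Q(se_1,s/10)$. This has probability at least $c$ and preserves (i)--(iii). The probability of doing so and ending at $y'$ is a harmonic function of the starting point on $Q(\frac{29}{30}se_1,s/50)$. The Harnack inequality now gives the claim, with $H$ the normalised hitting distribution from a fixed point of $W$.
\end{proof}

Crossings from other points and in other directions are defined by lattice symmetries. A first consequence is that cut times are found with high probability over a wide range of scales.

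\begin{lem}\label{global}
For $\varepsilon>0$ there is $A$ such that, for all large $s$, with probability at least $1-\varepsilon$ the path $S[0,\infty)$ has a cut time between its first visits to $\partial Q(s)$ and $\partial Q(As)$.
\end{lem}

\begin{proof}
Let $s_i=B^is$, with $B\ge10$ an integer. Let $E_i$ be the event that, on first reaching $\partial Q(s_i)$, the walk makes a crossing at scale $s_i$ in the outward direction $e$, and then avoids $Q(2s_i)\cap\{y\cdot e\le9s_i/5\}$ until it reaches $\partial Q(s_{i+1})$. Given the past, $E_i$ has probability at least $c$, uniformly in $B$. If $E_i$ occurs and the walk does not return to $Q(2s_i)$ from $\partial Q(s_{i+1})$, then the crossing contains a cut time of $S[0,\infty)$. Using $m$ values of $i$, the probability of failure is at most $(1-c)^m+Cm/B$. Choose $m$, and then $B$, large.
\end{proof}

The main result of this section is the following.

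\begin{propn}\label{switch}
There are constants $c_1,C\in(0,\infty)$, with $c_1\le1/2$, such that for each $t\in(0,\pi/2]$ there are an integer $\ell\le Ct^{-1/\beta}$ and a set $\Omega$ of paths from $0$, partitioned into classes, with these properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item No member of $\Omega$ is an initial segment of another, and $\sum_{\omega\in\Omega}p(\omega)\ge c_1$.
\item Each $\omega\in\Omega$ lies in $Q(11\ell)\cap\{y_1>-\ell\}$ and ends in $Q(10\ell e_1,\ell)$.
\item Each $\omega\in\Omega$ splits at two cut times as $\omega^-\oplus\omega^0\oplus\omega^+$, where $\omega^-$ and $\omega^+$ depend only on the class, $\omega^-\oplus\omega^0\subset Q(\ell)$, and $\omega^0\oplus\omega^+\subset\{y_1>0\}$.
\item For each class $\mathcal C$,
\[\Big|\sum_{\omega\in\mathcal C}p(\omega)e^{it|\LE(\omega^0)|}\Big|\le e^{-c_1}\sum_{\omega\in\mathcal C}p(\omega).\]
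\end{enumerate}
\end{propn}

\begin{proof}
For $t$ bounded away from zero, take $\ell=2$ and a single class of two paths. One is the straight path from $0$ to $20e_1$, with $\omega^0=(e_1,2e_1)$. The other has $\omega^0=(e_1,e_1+e_2,2e_1+e_2,2e_1)$ instead. It remains to treat small $t$.

Given a self-avoiding path $\Gamma=(v_0,\dots,v_m)$ in $\Z^3$, a \emph{chain} along $\Gamma$ is a concatenation of crossings of the successive segments $[sv_{i-1},sv_i]$. The tubes in (i) around non-consecutive segments are disjoint, and consecutive tubes meet only within $s/10$ of the common endpoint. By (ii), the times $j,k$ of each crossing are therefore cut times of the chain.

Let $\Gamma_1=(0,e_1,2e_1,3e_1,4e_1)$. Obtain $\Gamma_2$ from it by replacing the edge $(e_1,2e_1)$ with the three-sided detour through $e_1+Je_2$ and $2e_1+Je_2$, where $J$ is chosen below. Split a chain $\omega$ from $0$ along $\Gamma_i$ at the time $j$ of its first crossing and the time $k$ of its last, and set $G(\omega):=|\LE(\omega^-\oplus\omega^0)|$. By (iii), $G\ge2J\kappa s^\beta$ along $\Gamma_2$.

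After the chain, the walk avoids $Q((J+5)s)\cap\{y_1\le19s/5\}$ for ever with probability at least $c(J)$, and then $G\le\tau_{(J+5)s}$. By (F2),
\begin{equation}\label{long}
\sum_{\omega\text{ along }\Gamma_i}p(\omega)\mathbf 1\{G(\omega)>\Lambda s^\beta\}\to0\qquad\text{as }\Lambda\to\infty,
\end{equation}
uniformly in large $s$. For $i=1$ we may take $J=0$ in this argument.

Let $\chi$ be the pair formed by the first and last crossings of a chain. Let $\nu(\chi)$ be the product of their weights, multiplied by $H(y')$, where $y'$ is the start of the last crossing and $H$ is translated to $Q(3se_1,s/100)$. The measure $\nu$ has total mass at least $c_0^2$. The paths $\Gamma_1$ and $\Gamma_2$ have the same penultimate edge. So, by Lemma \ref{crossing}, the total weight $W_i(\chi)$ of the chains along $\Gamma_i$ with given $\chi$ satisfies
\[W_i(\chi)\ge b_i\nu(\chi),\qquad b_i:=c_0^{|\Gamma_i|-2}.\]

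Choose $\Lambda_1$ so that the sum in (\ref{long}) for $i=1$ is at most $b_1c_0^2/8$. Next choose $J$ with $2J\kappa\ge\Lambda_1+1$. Then choose $\Lambda_2\ge1$ so that the sum for $i=2$ is at most $b_2c_0^2/8$. Discard $\chi$ if, for either $i$, its chains along $\Gamma_i$ with $G>\Lambda_is^\beta$ weigh more than $b_i\nu(\chi)/2$, or if $W_1(\chi)+W_2(\chi)>8c_0^{-2}\nu(\chi)$. By Markov's inequality, each of these three conditions removes $\nu$-mass at most $c_0^2/4$.

For each remaining $\chi$ with $\nu(\chi)>0$, form a class from its chains along $\Gamma_i$ with $G\le\Lambda_is^\beta$, for $i=1,2$. Each type carries a proportion at least $c$ of the weight of the class, and values of $G$ of different types differ by an amount in $[s^\beta,\Lambda_2s^\beta]$. Take $s=\lfloor(t\Lambda_2)^{-1/\beta}\rfloor$, which is large for small $t$. If $G,G'$ are independent samples from a class with normalised weights, then
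\[|\bE e^{itG}|^2=\bE\cos(t(G-G'))\le1-2c^2(1-\cos(ts^\beta))\le1-c'.\]
Since $\omega^-$ is constant on the class, this is (d).

Finally, set $\ell=(J+5)s$. Extend $\omega^+$ by an arbitrary chain along the straight path from $4e_1$ to $10(J+5)e_1$, and let each choice of extension define a separate class. The total weight remains bounded below. Every path ends at its first visit to $Q(10\ell e_1,s/100)$, which gives (a). Properties (b) and (c) follow from (i) and (ii).
\end{proof}

\section{Escape estimates and conditioning}\label{esc}

Let $\sigma_r$ be the time of the last visit of $S$ to $z:=\gamma(\tau_r)$, and let $\mathcal F_r$ be generated by $S[0,\sigma_r]$. These $\sigma$-algebras increase with $r$. We have $S[0,\sigma_r]=\pi$ exactly when $S$ begins with $\pi$, the path $\LE(\pi)$ first meets $\partial Q(r)$ at its endpoint, and $S$ avoids $\LE(\pi)$ afterwards. Thus, given $\mathcal F_r$, the path $S[\sigma_r,\infty)$ is a walk from $z$ conditioned to avoid $\eta:=\gamma[0,\tau_r]$ at positive times, and its loop-erasure is $\gamma[\tau_r,\infty)$.

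Let $e$ be the outward normal of the face of $Q(r)$ containing $z$. For an integer $s\ge1$, let $a(s)$ be the probability that a walk from $z$ avoids $\eta$ from time $1$ until it hits $\partial Q(z,s)$, and let $a(\infty)$ be the probability that it avoids $\eta$ at all positive times. Non-integer arguments of $a$ are rounded down. The next lemma is a standard boundary estimate (compare \cite{Mas,BM}), whose short proof we include.

\begin{lem}\label{face}
With probability at least $a(s)/6$, a walk from $z$ avoids $\eta$ until it hits $\partial Q(z,s)$, and hits it on the outer face $\{(y-z)\cdot e=s\}$. Moreover, $a(\infty)\ge c(s/r)a(s)$ for $s\le r$.
\end{lem}

\begin{proof}
Let $q(y)$ be the probability that a walk from $y\in Q(z,s)$ first hits $\partial Q(z,s)$ on the outer face. Then $q(z)=1/6$, and $q(y)\le1/6$ whenever $(y-z)\cdot e\le0$. To see the latter, run the walk in continuous time, so that its coordinates are independent. The $e$-coordinate must first return to that of $z$, while the exit times of the other two are stochastically largest from the centre.

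By the strong Markov property, the probability of hitting $\eta$ and then ending on the outer face is at most $(1-a(s))/6$. This proves the first claim. From the outer face, the walk avoids $Q(r)$ for ever with probability at least $cs/r$, by the gambler's ruin estimate and transience.
\end{proof}

We next refine the time-reversal bound for the one-point function (see \cite{BM,Shi}) so as to allow an arbitrary weight away from the point. Given $x$ and $\rho$, an \emph{excursion} of a path runs from an entrance into $Q(x,\rho/2)$ to the next exit from $Q(x,\rho)$. Let $N$ be the number of successive excursions.

\begin{lem}\label{decouple}
Let $X$ be a simple random walk started outside $Q(x,\rho)$, and let $F\ge0$ be a function of the set $X[1,\infty)\setminus Q(x,\rho)$. Then
\[\bE[F;\,x\in\LE(X)]\le C\rho^{\beta-3}\,\bE[N^2F].\]
\end{lem}

\begin{proof}
We may assume that $\rho$ is large. We have $x\in\LE(X)$ if and only if there is a $k$, necessarily unique, such that $X_k=x$ and $X[k+1,\infty)$ avoids $\LE(X[0,k])$. Applying (F5) to $X[0,k]$ does not change $F$. The left-hand side therefore equals $\bE[FY]$, where $Y$ is the number of $k$ such that $X_k=x$ and $X[k+1,\infty)$ avoids $\LE(X_k,X_{k-1},\dots,X_0)$.

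Condition on the path outside the excursions, including their endpoints. This determines $F$ and $N$, and the excursions become independent walks conditioned on their exit points. It suffices to show that the $j$th excursion contributes at most $Cj\rho^{\beta-3}$ to the conditional mean of $Y$.

Suppose this excursion runs from $v$ to $v'$, and let $h(y)$ be the probability of leaving $Q(x,\rho)$ at $v'$ from $y$. Splitting the excursion at time $k$ and reversing the first part gives two paths $\omega,\omega'$ from $x$, ending at $v,v'$, with weight $p(\omega)p(\omega')/h(v)$. Let $\omega_0,\omega_0'$ be their initial segments up to $\partial Q(x,\rho/4)$. Let $V_s$ be the event that $\omega_0'$ avoids, at positive times, the part of $\LE(\omega_0)$ up to its first visit to $\partial Q(x,s)$. If $s\le c_2\rho$, with $c_2$ small, a walk from $\partial Q(x,\rho/4)$ avoids $Q(x,s)$ with probability at least $1/2$. So, by (F3), the pairs $(\omega_0,\omega_0')$ in $V_s$ have total weight at most $Cs^{\beta-2}$.

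Let $d$ be the distance from $x$ to the part of $(X_k,\dots,X_0)$ that follows $\omega_0$. If $k$ is counted by $Y$ and $d>s$, then $V_s$ occurs. Take $s$ to be the largest of $1,2,4,\dots$ with $s<d$ and $s\le c_2\rho$. If there is none, take $s=1/2$ and let $V_s$ be the sure event. Then either $d\le2s$ or $s>c_2\rho/2$.

The continuations of $\omega'_0$ have total weight at most $Ch(v)$, by the Harnack inequality. The continuations of $\omega_0$ have total weight at most $C/\rho$, and those that visit $Q(x,2s)$ have weight at most $Cs/\rho^2$. Each of the $j-1$ earlier excursions visits $Q(x,2s)$ with conditional probability at most $Cs/\rho$, again by the Harnack inequality. The contribution is therefore at most
\[\sum_{s}Cs^{\beta-2}\,\frac{js}{\rho^2}\le Cj\rho^{\beta-3},\]
where the sum is over dyadic $s\le c_2\rho$ and we used $\beta>1$.
\end{proof}

Call an integer $r\ge1$ \emph{admissible} for $x$ if $\|x\|\ge4r$ or $\|x\|\le r/2$. From now on we write
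\[X:=S[\sigma_{2r},\infty),\]
so that for admissible $r$ we have $\{x\in\LE(X)\}=\{\tau_{2r}<T_x<\infty\}$. Given $\mathcal F_{2r}$, let $\hat\bP$ be the law of a walk from $z=\gamma(\tau_{2r})$ conditioned to avoid $\eta=\gamma[0,\tau_{2r}]$ only until it hits $\partial Q(z,r/2)$.

\begin{lem}\label{cond}
Let $r\ge8$ be admissible for $x$, and let $F\ge0$ be a function of $S[0,\sigma_{2r}]$ and of the set $X[1,\infty)\setminus Q(x,r/4)$. Then
\[\bE[F;\,x\in\LE(X)\mid\mathcal F_{2r}]\le Cr^{\beta-3}\,\hat\bE[F^2]^{1/2}.\]
\end{lem}

\begin{proof}
Apply Lemma \ref{decouple} with $\rho=r/4$, to $F$ multiplied by the indicator that $X[1,\infty)$ avoids $\eta\setminus Q(x,r/4)$. Since $Q(z,r/2)$ is disjoint from $Q(x,r/4)$, the left-hand side is at most
\[Cr^{\beta-3}\,\frac{a(r/2)}{a(\infty)}\,\hat\bE[N^2F].\]
The ratio is bounded by Lemma \ref{face}, and $N$ has a uniform geometric tail under $\hat\bP$. Now use the Cauchy--Schwarz inequality.
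\end{proof}

\section{Resampling and regularity in time}\label{time}

The following bound on characteristic functions is the central estimate of the article. For a small constant $c>0$, set
\[\Theta(r,t):=\exp\big(-c(|t|r^\beta)^{1/(4\beta)}\big).\]

\begin{propn}\label{fourier}
Let $r\ge1$ be an integer and $|t|\le\pi/2$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Let $S'$ be an independent walk started outside $Q(3r)$. Suppose that $|\Phi|\le1$, and that $\Phi$ is a function of $X$, $S'$ and the sets $S[0,\sigma_{2r}]\setminus Q(2r)$ and $\gamma\cap S'[0,\infty)$. Then $|\bE[e^{it\tau_{2r}}\Phi]|\le C\Theta(r,t)$.
\item Let $r$ be admissible for $x$, and let $\Phi$ be a function of $X$ with $|\Phi|\le1$. Then $|\bE[e^{it\tau_{2r}}\Phi;\,x\in\LE(X)]|\le Cr^{\beta-3}\Theta(r,t)$.
\end{enumerate}
\end{propn}

\begin{proof}
We may assume $t>0$. Take $\ell$ and $\Omega$ from Proposition \ref{switch}, and set
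\[K:=\lfloor(r/\ell)^{1/4}\rfloor,\qquad w:=\lfloor r/(K+1)\rfloor.\]
It is enough to prove the bounds with $e^{-cK}$ in place of $\Theta$. By Lemma \ref{cond} with $F=1$, we may assume that $K$ is large, so that $w\ge cK^3\ell\ge100\ell$. In case (b), all references to $S'$ below are to be ignored.

Let $r_j:=r+jw$ for $1\le j\le K$, and $r_{K+1}:=2r$. Write $z_j:=\gamma(\tau_{r_j})$ and $D_j:=Q(z_j,2\ell)$. Call $j\le K$ \emph{open} if
\[S[\sigma_{r_j},\sigma_{r_{j+1}}]=\alpha\oplus\omega\oplus\alpha',\]
where $\alpha$ ends at its first visit to $\partial Q(z_j,\ell)$ and does so on the outer face, $\omega$ is a copy of a member of $\Omega$, and $\alpha'$ avoids $D_j$. The copy is translated to the end of $\alpha$ and turned by a fixed symmetry taking $e_1$ to the outward normal $e$. This decomposition is unique, by Proposition \ref{switch}(a). Call $j$ \emph{active} if it is open and neither $S[\sigma_{r_{j+1}},\infty)$ nor $S'$ visits $D_j$. Let $I$ be the set of active indices.

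\emph{Step 1: resampling.} Let $j\in I$. The path $\alpha\oplus\omega^-\oplus\omega^0$ lies in $D_j$, which is not visited after $\omega$. Also $\alpha$ is disjoint from $\omega^0\oplus\omega^+$. So the two ends of $\omega^0$ are cut times of $S[\sigma_{r_j},\infty)$.

Replace $\omega$ by another member of its class. The new piece lies outside $Q(r_j)$, so $S[0,\sigma_{r_j}]$ is unchanged. The only change in $\gamma$ is that its subpath $\LE(\omega^0)\subset D_j$ is replaced by the corresponding subpath for the new piece. For $k>j$, the point $z_k$ and the path $S[\sigma_{r_k},\infty)$ are thus unchanged. For $k<j$, any piece $\alpha\oplus\omega$ belonging to $k$ is completed before $\sigma_{r_j}$, and $D_k\cap D_j=\emptyset$. Hence the replacement preserves $I$, as well as $X$ and $\Phi$.

Given $X$ and $S'$, the possible values $\pi$ of $S[0,\sigma_{2r}]$ have probabilities proportional to $p(\pi)$. The replacements partition these values into products of $|I|$ classes. On each product the pieces are independent, and $\tau_{2r}$ is a constant plus the sum of their lengths $|\LE(\omega^0)|$. By Proposition \ref{switch}(d),
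\begin{equation}\label{resample}
|\bE[e^{it\tau_{2r}}\Phi]|\le\bE\big[|\Phi|e^{-c_1|I|}\big].
\end{equation}
In case (b) we include the indicator of $\{x\in\LE(X)\}$ in $\Phi$.

\emph{Step 2: many indices are open.} Fix $j$ and condition on $\mathcal F_{r_j}$. Let $h(y)$ be the probability that a walk from $y$ never visits $\eta=\gamma[0,\tau_{r_j}]$, and let $h^*:=\max_{D_j}h$. Then $a(\infty)\le a(\ell)h^*$.

Let $M$ be a large even integer, and let $D'$ be the reflection of $D_j$ in the plane $\{(y-z_j)\cdot e=M\ell/2\}$. Since $\eta\subset\{(y-z_j)\cdot e\le0\}$, the reflection coupling gives $\max_{D'}h\ge h^*$. By the Harnack inequality, $\min_{D'}h\ge ch^*$, with $c$ independent of $M$. A walk from $D'$ therefore avoids $\eta\cup D_j$ with probability at least $(c-C/M)h^*$, which is at least $ch^*/2$ for a suitable fixed $M$.

From the end of $\omega$, a walk reaches $D'$ while staying in $\{(y-z_j)\cdot e>2\ell\}$ with probability at least $c$. Combining this with Lemma \ref{face} and Proposition \ref{switch}(a),
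\[\bP(j\text{ is open}\mid\mathcal F_{r_j})\ge\frac{(a(\ell)/6)\,c_1\,ch^*}{a(\infty)}\ge c.\]
Openness of $j$ is $\mathcal F_{r_{j+1}}$-measurable. So the number $O$ of open indices satisfies
\begin{equation}\label{open}
\bE e^{-2c_1O}\le e^{-cK}.
\end{equation}

\emph{Step 3: few cubes are revisited.} For $k\le K$, let $N_k$ be the number of $j<k$ such that $S[\sigma_{r_k},\sigma_{r_{k+1}}]$ visits $D_j$. Let $N_{K+1}$ and $N'$ be the numbers of cubes $D_j$ visited by $X$ and by $S'$. Then
\[|I|\ge O-\sum_{k\le K}N_k-N_{K+1}-N'.\]

The cubes are at least $w/2$ apart. So a walk started at least $w/4$ from each cube of a given subfamily visits $m$ or more of them with probability at most $(CK\ell/w)^m\le(C/K^2)^m$. Thus $\bE[e^{N'}\mid S]\le C$. Applying the same bound from the first visit to $\partial Q(z_k,w/2)$, and then Lemma \ref{face}, we find for $k\le K+1$ that
\[\bE[e^{2N_k}\mid\mathcal F_{r_k}]\le1+\frac{a(w/2)}{a(\infty)}\sum_{m\ge1}(Ce^2/K^2)^m\le1+C/K.\]
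The same bound holds for $\hat\bE[e^{2N_{K+1}}]$, because $a(r/2)\ge a(\infty)$.

For $k\le K$, the variable $N_k$ is $\mathcal F_{r_{k+1}}$-measurable, so $\bE\exp(\sum_{k\le K}N_k)\le C$. By (\ref{open}) and the Cauchy--Schwarz inequality, the $\mathcal F_{2r}$-measurable variable
\[Z:=\exp\Big(-c_1O+c_1\sum_{k\le K}N_k\Big)\]
has $\bE Z\le Ce^{-cK}$. Since $e^{-c_1|I|}\le Ze^{N_{K+1}+N'}$, part (a) follows from (\ref{resample}). For (b), the cubes $D_j$ lie in $Q(2r)\setminus Q(r)$ and so are disjoint from $Q(x,r/4)$. Lemma \ref{cond} gives $\bE[e^{N_{K+1}};x\in\LE(X)\mid\mathcal F_{2r}]\le Cr^{\beta-3}$, and (b) follows in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ptime}]
We prove slightly more. Let $r$ be admissible for $x$, let $E\subset\{x\in\LE(X)\}$ be an event determined by $X$, and set $q(n):=\bP(T_x=n,\,E)$. On $E$, the difference $T_x-\tau_{2r}$ is a function of $X$. By Proposition \ref{fourier}(b), the transform $\hat q(t):=\sum_ne^{itn}q(n)$ satisfies $|\hat q(t)|\le Cr^{\beta-3}\Theta(r,t)$ for $|t|\le\pi/2$. As $q$ is supported on one parity class,
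\[q(n)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-itn}\hat q(t)\,dt,\qquad n\equiv x.\]
Consequently, for $n,n'\equiv x$,
\begin{equation}\label{lip}
q(n)\le Cr^{-3},\qquad|q(n)-q(n')|\le Cr^{-3-\beta}|n-n'|.
\end{equation}
For $\|x\|\ge4$, take $r=\lfloor\|x\|/4\rfloor$ and $E=\{x\in\gamma\}$. The case $\|x\|<4$ is trivial.
\end{proof}

\section{Coupling and regularity in space}\label{space}

Moving the target point is equivalent to moving the starting point. The effect of the latter ends at the first common cut time of two coupled walks.

\begin{proof}[Proof of Proposition \ref{pspace}]
Let $\varepsilon\in(0,1)$ and $r=\lfloor\frac14\min(\|x\|,\|x'\|)\rfloor$. We choose small constants $\delta_1,\delta_2,\delta_3,\delta$ in this order, and then take $r$ large. Let $S'$ be a walk from the even vertex $x-x'$, and let $\gamma'=\LE(S')$. The time at which $\gamma'$ visits $x$ has the law of $T_{x'}$.

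Set $n_0=\lfloor(\delta_3r)^2\rfloor$. The laws of $S_{n_0}$ and $S'_{n_0}$ are within $C\delta/\delta_3$ in total variation. Couple them optimally, with $S'[0,n_0]$ a function of $S[0,n_0]$ and an independent variable $V$, and give the two walks the same increments after time $n_0$.

Let $E$ be the event that $S_{n_0}=S'_{n_0}$ and that some $k\in[n_0,\sigma_{2r}]$ has the following properties: it is a cut time of both $S[0,\sigma_{2r}]$ and $S'[0,\sigma_{2r}]$, the paths $S[0,k]$ and $S'[0,k]$ lie in $Q(\delta_1r)$, and their loop-erasures have length at most $\varepsilon r^\beta$. This event is determined by $\mathcal F_{2r}$ and $V$.

We can make $\bP(E^c)$ as small as we like. By Lemma \ref{global}, with high probability $S$ has a cut time $k$ between its first visits to $\partial Q(\delta_2r)$ and $\partial Q(\delta_1r)$. With high probability both walks also stay in $Q(\sqrt{\delta_2\delta_3}\,r)$ up to time $n_0$, and $S$ does not return there from $\partial Q(\delta_2r)$. Then $k$ is a cut time of $S'$ too. The two loop-erasures are then initial segments of $\gamma$ and $\gamma'$ inside $Q(\delta_1r)$, so (F2) controls their lengths.

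If $E$ occurs and $X$ avoids $Q(\delta_1r)$, then $\gamma$ and $\gamma'$ coincide from the vertex $S_k$ onwards. Apply Lemma \ref{cond} with $F=1$, and with $F$ the indicator that $X$ visits $Q(\delta_1r)$. It shows that the probability that $x\in\gamma$ while one of these two conditions fails is at most
\[Cr^{\beta-3}\big(\bP(E^c)+\sqrt{\delta_1}\big)\le\varepsilon r^{\beta-3}.\]
Therefore
\[\bP\big(|T_x-n|\le\sqrt\varepsilon r^\beta\big)\le\bP\big(|T_{x'}-n|\le(\sqrt\varepsilon+\varepsilon)r^\beta\big)+\varepsilon r^{\beta-3}.\]
Dividing by $\sqrt\varepsilon r^\beta$ and applying Proposition \ref{ptime} on each side gives $\bP(T_x=n)\le\bP(T_{x'}=n)+C\sqrt\varepsilon r^{-3}$. The same holds with $x$ and $x'$ exchanged, and $\varepsilon$ was arbitrary.
\end{proof}

\section{Subharmonicity and decay at the origin}\label{origin}

When $x$ is close to the origin, we decompose according to how far $\gamma$ travels before visiting $x$. For admissible $r$, let
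\[E_r:=\{\tau_{2r}<T_x<\tau_{32r}\},\]
which is determined by $X$.

\begin{lem}\label{mass}
Let $r$ be admissible for $x$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item For $n\ge1$, $\bP(E_r,\,T_x\ge n)\le Cr^{\beta-3}\exp(-c(n/r^\beta)^{1/2})$.
\item For $\varepsilon>0$ there is $\delta>0$ such that $\bP(E_r)\le\varepsilon r^{\beta-3}$ whenever $r$ is large and $\|x\|\le\delta r$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\tau_{32r}\le Cr^3$, we may assume that $r$ is large. Let $\gamma_u$ be the path from $u$ to infinity in the uniform spanning tree, so that $\gamma_u-u$ has the law of $\gamma$. For $y\in\partial Q(2r)$, condition on $\gamma_y$, and let $h_y(u)$ be the probability that a walk from $u$ first meets $\gamma_y$ at $y$. By Wilson's algorithm, $h_y(u)=\bP(y\in\gamma_u\mid\gamma_y)$. Let $h^L_y(u)$ be the probability that the walk does this without leaving $Q(Lr)$.

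The function $h_y^L$ is non-negative, and at each vertex other than $y$ it is either harmonic or zero. It is therefore subharmonic off $y$. For $u\in Q(3r)$,
\[h_y(u)\le h^L_y(u)+(C/L)\max_{\partial Q(3r)}h_y.\]
Fixing $L\ge32$ large, and using the mean value inequality for subharmonic functions, we obtain
\begin{equation}\label{mvi}
\max_{Q(r)}h_y\le2\max_{Q(r)\cup\partial Q(3r)}h_y^L\le Cr^{-3}\sum_uh_y^L(u).
\end{equation}

For $m\ge0$, consider the self-avoiding paths in $Q(32r)$ from $\partial Q(2r)$ to $x$ of length at least $m$. Let $\mathcal A_m$ consist of those with no proper final segment of the same kind. Each $\gamma_u$ contains at most one member of $\mathcal A_m$. Writing $y$ for the first vertex of $\xi\in\mathcal A_m$,
\begin{equation}\label{sumxi}
\bP(E_r,\,T_x-\tau_{2r}\ge m)\le\sum_{\xi\in\mathcal A_m}\bE[h_y(0);\ \gamma_y\text{ begins with }\xi].
\end{equation}
By (\ref{mvi}) and Wilson's algorithm, this is at most
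\[Cr^{-3}\sum_u\bP\big(\gamma_u\text{ contains some }\xi\in\mathcal A_m\text{ and stays in }Q(Lr)\text{ until it reaches }x\big).\]
Translate the $u$th term by $-u$. The event then requires that $\gamma(k)=x-u$ for some $m\le k<\tau_{3Lr}$, and each $k$ corresponds to only one $u$. Hence (\ref{sumxi}) is at most $Cr^{-3}\bE[\tau_{3Lr};\tau_{3Lr}\ge m]$. Also, by Lemma \ref{cond},
\[\bP(E_r,\,\tau_{2r}\ge m)\le Cr^{\beta-3}\bP(\tau_{2r}\ge m).\]
Taking $m=n/2$ and applying (F2) proves (a).

For (b), take $m=0$. In (\ref{sumxi}), use the sharper bound
\[h_y(0)\le\bP_0\big(\text{the walk reaches }\partial Q(r)\text{ without meeting }\gamma_y\big)\max_{Q(r)}h_y.\]
After the translation, the additional factor is at most
\[\Psi:=\max\ \bP_v\big(\text{the walk reaches }\partial Q(v,r)\text{ without meeting }\gamma[j,\infty)\big),\]
where the maximum is over $j<k<\tau_{3Lr}$ with $\|\gamma(j)-\gamma(k)\|\ge r$, and over $v\in Q(\gamma(k),\delta r)$. Thus $\bP(E_r)\le Cr^{-3}\bE[\tau_{3Lr}\Psi]$.

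By (F6)(i), for small $\delta'$ it holds with high probability that $\gamma[0,j]$ is further than $\delta'r$ from $\gamma(k)$ for all such $j,k$. Applying (F6)(ii) with $a=\delta'/3$ then shows that $\Psi$ is small with high probability once $\delta$ is small. Since $\Psi\le1$, part (b) follows from (F2) and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{porigin}]
Let $R=n^{1/\beta}$ be large, and let $x\equiv n$. Set $\rho_0=\lfloor\|x\|/4\rfloor$ if $\|x\|\ge4$, and $\rho_0=8$ otherwise. The radii $\rho_j=16^j\rho_0$, $j\ge0$, are all admissible for $x$, and the events $E_{\rho_j}$ cover $\{T_x=n\}$.

For one such radius $r$, let $q(k)=\bP(T_x=k,\,E_r)$. By (\ref{lip}), $q(n+2k)\ge q(n)/2$ for $0\le k\le cq(n)r^{3+\beta}$. Summing over these $k$ gives $\bP(E_r,T_x\ge n)\ge cq(n)^2r^{3+\beta}$. Hence
\[R^3\,\bP(T_x=n)\le C\sum_{j\ge0}(R/\rho_j)^3\Big(\rho_j^{3-\beta}\,\bP(E_{\rho_j},\,T_x\ge n)\Big)^{1/2}.\]
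By Lemma \ref{mass}(a), the terms with $\rho_j\notin[R/M,MR]$ have a sum that tends to zero as $M\to\infty$, uniformly in $x$ and $n$. For fixed $M$, boundedly many terms remain. By Lemma \ref{mass}(b), each of them is small when $\|x\|\le\varepsilon R$, with $\varepsilon$ small and $n$ large.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Local limit theorems for lengths}\label{len}

Both remaining theorems follow from Proposition \ref{fourier}(a).

\begin{proof}[Proof of Theorem \ref{length}]
Let $T$ be the exit time of $S$ from the ball. Take $r=\lfloor cR\rfloor$, with $c$ so small that the probability $\psi(y)$ of never visiting $Q(2r)$ is at least $1/2$ for every $y$ outside the ball. Let $E$ be the event that $S[T,\infty)$ avoids $Q(2r)$. By the strong Markov property,
\[\varphi_R(t):=\bE e^{itM_R}=\bE\big[e^{itM_R}\psi(S_T)^{-1};E\big].\]
The event $E$ says that $S[0,\sigma_{2r}]$ stays in the ball, and that $X$ avoids $Q(2r)$ after leaving the ball. On $E$, the point $S_T$ is the exit point of $X$, and $M_R-\tau_{2r}$ is the length of the loop-erasure of $X$ stopped there. Moreover, $(-1)^{M_R}$ is a function of $S_T$. So Proposition \ref{fourier}(a) gives
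\[|\varphi_R(t)|+|\varphi_R(\pi+t)|\le C\Theta(r,t),\qquad|t|\le\pi/2.\]

By (F1), $\varphi_R(R^{-\beta}t)$ converges pointwise. Its limit decays faster than any power, and so is the Fourier transform of a $C^\infty$ density $g$. Now
\[\frac{\bP(M_R=n)+\bP(M_R=n+1)}2=\frac1{2\pi}\int_{-\pi/2}^{3\pi/2}\frac{1+e^{-it}}2\,e^{-itn}\varphi_R(t)\,dt.\]
Since $|1+e^{-it}|\le|t-\pi|$, the integral over $[\pi/2,3\pi/2]$ is $O(R^{-2\beta})$. By dominated convergence, the rest is $R^{-\beta}(g(R^{-\beta}n)+o(1))$, uniformly in $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ust}]
We may assume $\|x\|\ge5$. Let $r=\lfloor\|x\|/5\rfloor$, and let $b$ be the vertex at which the tree paths from $0$ and $x$ to infinity meet. By Wilson's algorithm, we may take the first path to be $\gamma$, and $b$ to be the point where an independent walk $S'$ from $x$ first hits $\gamma$. Then $d_{\mathcal U}(0,x)$ is the sum of $T_b$ and the length of the loop-erasure of $S'$ stopped at $b$.

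The vertex $b$ is determined by $S'$ and $\gamma\cap S'[0,\infty)$. If $b\notin Q(2r)$, then $T_b-\tau_{2r}$ is determined by $b$ and $X$. Proposition \ref{fourier}(a) therefore gives
\[\big|\bE[e^{itd_{\mathcal U}(0,x)};\,b\notin Q(2r)]\big|\le C\Theta(r,t),\qquad|t|\le\pi/2.\]
If $b\in Q(2r)$, then $b\notin Q(x,2r)$. Exchanging the roles of $0$ and $x$ gives the same bound on this event. Hence $|\bE e^{itd_{\mathcal U}(0,x)}|\le C\Theta(r,t)$ for $|t|\le\pi/2$.

Since $d_{\mathcal U}(0,x)\equiv x$, the inversion formula of Section \ref{time} gives the upper bound. The smoothness of $\tilde g$ and the local limit follow by dominated convergence, as in the previous proof.
\end{proof}

\end{document}
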